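\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\E}{\mathbf{E}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vr}{\bm{r}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vg}{\bm{g}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
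\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Delocalisation for noisy Toeplitz matrices]{Delocalisation of eigenvectors for non-Hermitian Toeplitz matrices with weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a banded $N\times N$ Toeplitz matrix with an i.i.d.\ noise of size $N^{-\gamma}$ added to each entry. Basak, Vogel and Zeitouni proved that for $\gamma>1$ most eigenvectors localise on about $N/\log N$ sites, and they predicted delocalisation for $\gamma<1$. We prove this prediction for all $1/2\le\gamma<1$, for every symbol, and for every real or complex noise with finite moments. All but $N^{1-c}$ eigenvectors are equidistributed. Each of the others consists of a flat part of explicit mass and a part attached to the boundary. We derive this from an eigenstate thermalisation theorem for $A+\delta X$ which holds for an arbitrary matrix $A$, for polynomially small $\delta$, and for every eigenvector, including those at spectral edges and outliers. The main tool is a decomposition of observables with a random singular component, which makes a stability analysis of the Dyson equation unnecessary.
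\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a non-normal matrix can be completely rearranged by a very small perturbation. For random perturbations the new position of the \emph{eigenvalues} is well understood in many models. Much less is known about the \emph{eigenvectors}. They are delocalised when the noise dominates the matrix, and they resemble the quasimodes of the unperturbed matrix when the noise is tiny. In this paper we ask how much noise is needed to randomise the eigenvectors, and which profile they then have. We first discuss Toeplitz matrices, for which this question was raised, and then the general principle behind the answer.

\subsection{Eigenvectors of noisy Toeplitz matrices}
Let $p(\zeta)=\sum_{|k|\le m}a_k\zeta^k$ be a Laurent polynomial and let $T_N(p)=(a_{j-k})_{j,k=1}^N$ be its Toeplitz matrix. The simplest example, $p(\zeta)=\zeta$, is a Jordan block. We study
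\begin{equation}\label{eq:model}
Y=T_N(p)+N^{-\gamma}X,
\end{equation}
where $X$ has independent, identically distributed (i.i.d.) centred entries of variance one. For $\gamma>1/2$ the noise vanishes in operator norm. Nevertheless it moves most eigenvalues to the curve $p(S^1)$, and their limiting distribution does not depend on $\gamma$; see \cite{DH,BPZ,SV}.

The eigenvectors do depend on $\gamma$. Basak, Vogel and Zeitouni \cite{BVZ} proved, under mild assumptions on $p$ and $X$, that for $\gamma>1$ most eigenvectors are localised on sets of size of order $N/\log N$. They approximate an eigenvector by a combination of the singular vectors of $T_N(p)-z$ with small singular values. They left the range $\gamma<1$ open, where their simulations point to delocalisation. In this range a growing number of singular vectors, about $N^{2-2\gamma}$, contribute to each eigenvector. To our knowledge the problem was open for $1/2<\gamma<1$ even for the Jordan block with Gaussian noise.

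Our first main result, Theorem~\ref{thm:toeplitz}, proves delocalisation in this whole range, so the transition occurs at $\gamma=1$. In fact it describes \emph{every} eigenvector. If $z$ is the eigenvalue, then the fraction
\begin{equation}\label{eq:mass}
\fm(z):=\min\Big\{1,\ \frac{N^{1-2\gamma}}{2\pi}\int_0^{2\pi}\frac{\dd\vartheta}{|p(e^{\ii\vartheta})-z|^2}\Big\}
\end{equation}
of the mass is spread evenly over $\{1,\dots,N\}$, and the rest lies in a thin boundary layer. Moreover, $\fm(z)=1-o(1)$ for all but a polynomially small fraction of the eigenvalues.

\subsection{Thermalisation under weak noise}
Delocalisation is often expressed by the bound $\|\vr\|_\infty\le N^{-1/2+\epsilon}$ on a unit eigenvector $\vr$. For mean-field non-Hermitian matrices such bounds were proved in \cite{RV,AEK,CL}. They cannot settle the present problem, since the factor $N^\epsilon$ hides the difference between $N/\log N$ and $N$ sites. What is needed is the limit of quadratic forms $\langle\vr,B\vr\rangle$. Statements of this kind are known as \emph{eigenstate thermalisation} or quantum unique ergodicity; see \cite{CES} for Wigner matrices.

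The closest earlier result is due to Cipolloni, Erd\H{o}s, Henheik and Schr\"oder \cite{CEHS}. They proved thermalisation with the optimal rate for the bulk singular vectors of $A+N^{-1/2}X$, where $A$ is bounded. This corresponds to $\gamma=1/2$. Weak noise has been studied in Rosenzweig--Porter models, see \cite{SW,Ben} and the recent work \cite{CEH}. Our isotropic bound \eqref{eq:iso} is in the spirit of those papers, and we do not regard it as the main novelty.

Our second main result, Theorem~\ref{thm:general}, concerns $A+\delta X$, where $\|A\|$, $\delta$ and $\delta^{-1}$ are only assumed to be polynomially bounded in $N$. It states that every eigenpair $(z,\vr)$ satisfies
\begin{equation}\label{eq:informal}
\langle\vr,B\vr\rangle\approx\Tr\Gamma^zB\quad\text{whenever $\|\Gamma^zB\|$ is small},\qquad
\Gamma^z=\frac{\delta^2}{(A-z)^*(A-z)+u}.
\end{equation}
Here $u\ge\delta^2$ is the smallest number for which $\Tr\Gamma^z\le1$.

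The following heuristic, which is not used in the proof, explains this formula. For complex Gaussian noise and a fixed unit vector $\vr$, the density of $(A+\delta X-z)\vr$ at the origin is proportional to $\exp(-\|(A-z)\vr\|^2/\delta^2)$; compare \cite{Fy25}. This is a Gibbs weight on the sphere, and $u$ is the Lagrange multiplier for the constraint $\|\vr\|=1$. As in Bose--Einstein condensation, a few low modes may take a macroscopic share of the mass. The condition on $\|\Gamma^zB\|$ says that $B$ does not see these modes. For Toeplitz matrices they lie at the boundary and carry the mass $1-\fm(z)$.

\subsection{A random decomposition of observables}
We take two ideas from \cite{CEHS}. The first is to split an observable into a \emph{singular} component, which gives the limit, and a \emph{regular} component, for which a trace with two Hermitised resolvents is much smaller than its naive size. The second is a transfer principle. An eigenvector with eigenvalue $z$ is a singular vector of $Y-z$, so estimates on singular vectors that hold for all $z$ at once apply to eigenvectors.

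In \cite{CEHS} the decomposition is computed from the solution of the Dyson equation and its stability operator. This uses a bounded solution and a lower bound on the density. Neither is available here: the deterministic approximation of the resolvent is large and very inhomogeneous, and its stability degenerates where the boundary part starts to appear. We change the method in three ways.

First, we never solve the Dyson equation. On the imaginary axis the self-energy is a single positive random number $\hat v$. We compare the resolvent with the free resolvent at this \emph{random} parameter. We replace $\hat v^2$ by $u$ only at the end, using that the matrices in \eqref{eq:informal} are monotone in $u$, so that their trace distance equals the difference of their traces.

Second, the singular component of $B$ is a \emph{random} multiple $\hat y$ of the identity. It is chosen so that the large terms in the two-resolvent equation cancel exactly, see \eqref{eq:key}.

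Third, we need no hierarchy of longer resolvent chains. The fluctuation in the two-resolvent equation is bounded in terms of the quantity that this equation determines, and two applications of this bound suffice. The resulting rate is polynomial but not optimal. In return, the argument needs no bulk assumption and treats real and complex noise together.

\subsection{Notations}
Traces are not normalised. We write $\|\cdot\|$, $\|\cdot\|_\hs$ and $\|\cdot\|_\tr$ for the operator, Hilbert--Schmidt and trace norms. We set $Z_{\vx\vy}:=\langle\vx,Z\vy\rangle$, and an index in place of a vector stands for the standard basis vector. The projections onto the two summands of $\C^{2N}=\C^N\oplus\C^N$ are $E_1$ and $E_2$. Vectors in $\C^N$ and $N\times N$ matrices are embedded into the \emph{second} summand, so the $N\times N$ identity $I$ becomes $E_2$. The letters $c,C$ denote positive $N$-independent constants, and $f\lesssim g$ means $f\le Cg$.

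An event holds \emph{with very high probability} if for each $D$ its complement has probability at most $N^{-D}$ for large $N$. We write $f\prec g$, or $f=O_\prec(g)$, if for each $\xi>0$ we have $|f|\le N^\xi g$ with very high probability, uniformly in all deterministic parameters. We say that $f\prec g$ \emph{on} $\Omega$ if $\bm 1_\Omega f\prec g$. Polynomially many such bounds may be combined by a union bound. An \emph{eigenpair} of $Y$ is a pair $(z,\vr)$ with $Y\vr=z\vr$ and $\|\vr\|=1$.

\section{Main results}

The noise satisfies the following condition throughout.

\begin{assumption}\label{ass}
The entries of the $N\times N$ matrix $X$ are independent copies of a fixed real or complex random variable with mean zero, variance one and finite moments of all orders.
\end{assumption}

We state the results for right eigenvectors. Left eigenvectors are covered by taking adjoints.

\subsection{Delocalisation for Toeplitz matrices}
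For the model \eqref{eq:model} we set $t:=N^{1-2\gamma}$ and define the set of \emph{interior} sites
\[
\cI:=\big\{j:\ t^{-1}(\log N)^2<j\le N-t^{-1}(\log N)^2\big\}.
\]
For $\gamma<1$ it misses only a fraction $O(N^{2\gamma-2}(\log N)^2)$ of the sites.

\begin{theorem}[Mass profile of all eigenvectors]\label{thm:toeplitz}
Fix a Laurent polynomial $p$ and $1/2\le\gamma<1$. Let $Y$ and $\fm$ be given by \eqref{eq:model} and \eqref{eq:mass}. The maxima below run over all eigenpairs of $Y$.
\begin{itemize}
\item[(i)] Uniformly in deterministic sets $S\subset\cI$,
\[
\max_{(z,\vr)}\Big|\sum_{j\in S}|r_j|^2-\fm(z)\frac{|S|}{N}\Big|\prec N^{-(1-\gamma)/120}.
\]
\item[(ii)] We have $\max_{(z,\vr)}\max_{j\in\cI}|r_j|^2\prec N^{-1}$.
\item[(iii)] The number of eigenvalues $z$ with $\fm(z)\le1-N^{-(1-\gamma)/12}$, counted with algebraic multiplicity, is $O_\prec(N^{1-(1-\gamma)/3})$.
\end{itemize}
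\end{theorem}

We call $z$ a \emph{bulk} point if $\fm(z)>1-N^{-(1-\gamma)/12}$. Applying (i) to $S=\cI$ and to the intersections of $\cI$ with intervals gives the predicted delocalisation.

\begin{corollary}[Equidistribution]\label{cor}
Let $0<c<(1-\gamma)/120$. With very high probability all but at most $N^{1-c}$ eigenvalues are in the bulk, and every eigenpair with $z$ in the bulk satisfies
\[
\Big|\sum_{j\in S}|r_j|^2-\frac{|S|}N\Big|\le N^{-c}\qquad\text{for all intervals }S\subset\{1,\dots,N\}.
\]
\end{corollary}

By (i) and (ii), a bulk eigenvector also has vanishing mass on every set of size $N^{1-\epsilon}$, even if the set depends on the eigenvector. For Gaussian noise a separate argument, given in Appendix~\ref{app:gauss}, extends this to all sets of size $o(N)$.

\begin{proposition}\label{prop:gauss}
Let the entries of $X$ be standard complex Gaussians and let $c$ be as above. With very high probability every eigenpair with $z$ in the bulk satisfies $\sum_{j\in S}|r_j|^2\le C(|S|/N)^{1/2}+N^{-c}$ for all $S\subset\{1,\dots,N\}$.
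\end{proposition}

\subsection{Eigenstate thermalisation for an arbitrary deformation}
Let $Y=A+\delta X$ with a deterministic $A\in\C^{N\times N}$ and $\delta>0$.

\begin{definition}[Thermal state]\label{def:state}
For $z\in\C$, $u>0$ and $\kappa\ge0$ set
\[
\Gamma^z(u):=\delta^2\big((A-z)^*(A-z)+u\big)^{-1},\qquad
u_\kappa(z):=\min\{u\ge\delta^2:\ \Tr\Gamma^z(u)\le1+\kappa\}.
\]
We write $\Gamma^z_\kappa:=\Gamma^z(u_\kappa(z))$ and $\Gamma^z:=\Gamma^z_0$.
\end{definition}

\begin{theorem}[Thermalisation of all eigenvectors]\label{thm:general}
Fix $C_0,\kappa>0$ and assume that $\|A\|\le N^{C_0}$ and $N^{-C_0}\le\delta\le N^{C_0}$. Let $B$ be a deterministic Hermitian matrix with $\|B\|\le1$, and let $\vx\in\C^N$ be deterministic. Then, simultaneously for all eigenpairs $(z,\vr)$ of $A+\delta X$,
\begin{align}
\big|\langle\vr,B\vr\rangle-\Tr\Gamma^zB\big|&\prec\|\Gamma^zB\|^{1/240},\label{eq:eth}\\
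|\langle\vx,\vr\rangle|^2&\prec\langle\vx,\Gamma^z_\kappa\vx\rangle.\label{eq:iso}
\end{align}
Both bounds are uniform in $A$, $\delta$, $B$ and $\vx$.
\end{theorem}

\begin{example}
For the Jordan block $\fm(z)=\min\{1,t/|1-|z|^2|\}$. So the eigenvectors are flat in the annulus $|1-|z|^2|\le t$, and a boundary part grows continuously as $z$ moves inwards.

For a second example take $\delta=N^{-1/2}$ and let $A$ have a single non-zero entry, at position $(1,1)$. Let $B$ be the projection onto the last $N-1$ coordinates. If $|z|\ge1+c$, then $u_0(z)\lesssim1/N$, and \eqref{eq:eth} gives the familiar overlap $|r_1|^2=1-|z|^{-2}+o(1)$ for an outlier.
\end{example}

\begin{remark}
The exponents $1/240$ and $(1-\gamma)/120$ are not optimal. In the bulk with $\delta=N^{-1/2}$ and bounded $A$, the rate in \cite{CEHS} is much better. We make no claim about the critical value $\gamma=1$ itself.
\end{remark}

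In Section~\ref{sec:proof} we deduce both theorems from two resolvent estimates. These are obtained in Section~\ref{sec:ll} from two master inequalities, which are proved in Section~\ref{sec:master}. Appendix~\ref{app:toeplitz} computes the thermal state of a Toeplitz matrix.

\section{Proof of the main results}\label{sec:proof}

\subsection{Hermitisation and regular observables}
In this subsection and in Sections~\ref{sec:ll} and \ref{sec:master} the point $z$ is deterministic. We absorb it into $A$ and write $\Gamma(u)=\delta^2(A^*A+u)^{-1}$. We assume that $\|A\|\le N^C$ and that the deterministic parameters $\delta,\eta,v,K$ lie in $[N^{-C},N^C]$, for an arbitrary fixed $C$. Let
\[
H=H_0+W,\qquad H_0:=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad W:=\delta\begin{pmatrix}0&X\\X^*&0\end{pmatrix}.
\]
The resolvent $G=G(\eta):=(H-\ii\eta)^{-1}$ is normal, satisfies $\Im G=\eta GG^*$, and has the form
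\begin{equation}\label{eq:block}
G=\begin{pmatrix}\ii\eta(YY^*+\eta^2)^{-1}&\eta^{-2}Y\Pi\\ \eta^{-2}\Pi Y^*&\ii\eta^{-1}\Pi\end{pmatrix},\qquad \Pi:=\frac{\eta^2}{Y^*Y+\eta^2}.
\end{equation}
Its two diagonal blocks have the same trace. The matrix $\Pi$ is a smoothed projection onto the singular vectors with singular values below $\eta$. We introduce the random numbers
\begin{equation}\label{eq:vhat}
\hat v:=\eta+\frac{\delta^2}{\eta}\Tr\Pi=\eta-\frac{\ii\delta^2}{2}\Tr G,\qquad
\hat K:=\frac{\eta\hat v}{\delta^2}=\frac{\eta^2}{\delta^2}+\Tr\Pi .
\end{equation}
As functions of $\eta$, $\hat K$ is increasing and $\hat K/\eta^2$ is decreasing. Finally, let $M(v):=(H_0-\ii v)^{-1}$. The following two propositions are proved in Section~\ref{sec:ll}.

\begin{proposition}[Isotropic law at the random parameter]\label{prop:iso}
Fix $\epsilon>0$. For deterministic $\vx,\vy\in\C^{2N}$, on the event $\{\hat K\ge N^\epsilon\}$,
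\begin{equation}\label{eq:isolaw}
\big|(G-M(\hat v))_{\vx\vy}\big|\prec\hat K^{-1/2}\,\hat v\,\|M(\hat v)\vx\|\,\|M(\hat v)\vy\|.
\end{equation}
\end{proposition}

Note that $\Im M(v)=vM(v)M(v)^*$ has lower right block $v\Gamma(v^2)/\delta^2$. We take imaginary parts in \eqref{eq:isolaw} with $\vx=\vy\in\C^N$, and then sum over a basis. On the same event this gives
\begin{align}
\langle\vx,\Pi\vx\rangle&=\hat K\,\langle\vx,\Gamma(\hat v^2)\vx\rangle\,\big(1+O_\prec(\hat K^{-1/2})\big),\label{eq:Pixx}\\
1-\eta/\hat v&=\Tr\Gamma(\hat v^2)\,\big(1+O_\prec(\hat K^{-1/2})\big).\label{eq:dyson}
\end{align}

\begin{proposition}[Two resolvents and a regular observable]\label{prop:two}
Fix $\epsilon>0$. Let $\eta,v$ be deterministic with $K:=\eta v/\delta^2\ge N^\epsilon$ and $\Tr\Gamma(v^2)\le2$. Let $B$ be deterministic and Hermitian with $\|B\|\le1$ and $\|\Gamma(v^2)B\|\le K^{-5}$. Then there is a random $\hat y\in\C$ such that, on the event $\{|\hat v/v-1|\le K^{-2}\}$,
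\[
\big|\hat y-\Tr\Gamma(v^2)B\big|\prec K^{-1/2},\qquad
\big\|\Pi^{1/2}(B-\hat yI)\Pi^{1/2}\big\|_\hs^2\prec K^{-1/6}.
\]
\end{proposition}

The trivial bound on the last quantity is of order $\Tr\Pi\lesssim K$. We must bring it below one to say anything about a single vector. The next lemma shows that the required event occurs at some scale.

\begin{lemma}[Choice of the scale]\label{lem:scale}
Let $K\ge N^\epsilon$. Let $\mathcal V$ be the set of the numbers $\delta\sqrt K(1+K^{-2}/3)^j$, $j=0,1,\dots$, that do not exceed $2\delta K\sqrt N$. With very high probability there is a $v\in\mathcal V$ such that, with $\eta:=K\delta^2/v$,
\begin{equation}\label{eq:scale}
|\hat v(\eta)/v-1|\le K^{-2},\qquad \Tr\Gamma(v^2)=1-K\delta^2/v^2+O_\prec(K^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\hat K\ge K$ at $\eta=\delta/\sqrt N$. Then $\hat v\ge K\delta\sqrt N$, so $\eta/\hat v\le1/K$ and $\Tr\Gamma(\hat v^2)\le K^{-2}$. By \eqref{eq:dyson} this is excluded with very high probability.

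The values $\eta_j$ corresponding to $\mathcal V$ decrease from $\delta\sqrt K$, where $\hat K\ge K$, to a value below $\delta/\sqrt N$, where $\hat K<K$. Take the last $j$ with $\hat K(\eta_j)\ge K$. By monotonicity $\hat K(\eta_j)\le(1+K^{-2}/3)^2\hat K(\eta_{j+1})\le(1+K^{-2})K$. Since $\hat v/v=\hat K/K$, this is the first claim. The second follows from \eqref{eq:dyson} and a union bound over $\mathcal V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
By homogeneity we may assume $\|B\|=1$.

\smallskip\noindent\emph{Transfer to a deterministic $z$.}
With very high probability all eigenvalues lie in the disc $|z|\le N^{C_0+2}$. Since $\delta^2\le u_\kappa\le N\delta^2$, we have $N^{-C}\le\Gamma^z_\kappa\le1$ there. If $(A-z)^*(A-z)$ and $(A-z')^*(A-z')$ differ by at most $h$ in norm, then $|u_\kappa(z)-u_\kappa(z')|\le h$ by Definition~\ref{def:state}, and hence $\Gamma^{z'}_\kappa\le(1+2h/\delta^2)\Gamma^z_\kappa$. The same holds for $\kappa=0$.

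We take a union bound over a grid of mesh $N^{-C_1}$, with $C_1$ large. It then suffices to prove \eqref{eq:eth} and \eqref{eq:iso} for a deterministic $z$, simultaneously for all unit vectors with $\|(Y-z)\vr\|\le N^{-C_1}$. We absorb $z$ into $A$. All scales below satisfy $\eta\ge\delta/(2\sqrt N)$ and $K\le N^C$, with $C$ independent of $C_1$. So we may assume $\|Y\vr\|\le\eta/K$.

\smallskip\noindent\emph{Proof of \eqref{eq:iso}.}
Apply Lemma~\ref{lem:scale} with $K=N^\epsilon$. We have $\|\Pi^{-1/2}\vr\|^2=1+\|Y\vr\|^2/\eta^2\le2$. So \eqref{eq:Pixx} gives
\[
|\langle\vx,\vr\rangle|^2\le2\langle\vx,\Pi\vx\rangle\prec N^\epsilon\langle\vx,\Gamma(v^2)\vx\rangle .
\]
Since $v^2\ge\delta^2$ and $\Tr\Gamma(v^2)\le1+\kappa$ by \eqref{eq:scale}, we have $v^2\ge u_\kappa$ and $\Gamma(v^2)\le\Gamma(u_\kappa)$. As $\epsilon$ is arbitrary, \eqref{eq:iso} follows.

\smallskip\noindent\emph{Proof of \eqref{eq:eth}.}
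Write $u=u_0$, $\Gamma=\Gamma(u)$ and $K:=\|\Gamma B\|^{-1/10}$. We have to bound the left side of \eqref{eq:eth} by $O_\prec(K^{-1/24})$. It is at most $2$, so we may assume $K\ge N^\epsilon$ for an arbitrarily small fixed $\epsilon$. Take $v$ from Lemma~\ref{lem:scale} and write $\Gamma_v:=\Gamma(v^2)$. Note that $v^2\ge K\delta^2$ and
\[
\|\vr-\Pi^{1/2}\vr\|^2\le\langle\vr,(I-\Pi)\vr\rangle\le\|Y\vr\|^2/\eta^2\le K^{-2}.
\]
Proposition~\ref{prop:two} and a union bound over $\mathcal V$ therefore give
\begin{equation}\label{eq:pre}
\langle\vr,B'\vr\rangle=\Tr\Gamma_vB'+O_\prec(K^{-1/12})\qquad\text{if }\|\Gamma_vB'\|\le K^{-5},
\end{equation}
for every Hermitian contraction $B'$ that is a deterministic function of $v$.

Suppose first that $v^2\ge u$. Then $\|\Gamma_vB\|\le K^{-10}$, so \eqref{eq:pre} applies to $B$. Also $\Gamma-\Gamma_v=\delta^{-2}(v^2-u)\Gamma_v\Gamma\ge0$ and $\Tr\Gamma_v\le\Tr\Gamma\le1$. Together with \eqref{eq:scale} this yields
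\[
|\Tr(\Gamma-\Gamma_v)B|\le\min\Big\{\frac{K\delta^2}{v^2}+O_\prec(K^{-1/2}),\ \frac{v^2}{\delta^2}K^{-10}\Big\}\prec K^{-1/2}.
\]

Now suppose that $v^2<u$. Then $u>\delta^2$, so $\Tr\Gamma=1$. As $\Gamma_v\ge\Gamma$, \eqref{eq:scale} gives
\begin{equation}\label{eq:trdist}
\|\Gamma_v-\Gamma\|_\tr=\Tr\Gamma_v-1\prec K^{-1/2}.
\end{equation}
If $u\le K^6\delta^2$, then $\|\Gamma_vB\|\le(u/v^2)K^{-10}\le K^{-5}$, and \eqref{eq:pre} with \eqref{eq:trdist} proves the claim.

If $u>K^6\delta^2$, then $\|\Gamma\|\le K^{-6}$. Let $P$ be the spectral projection of $\Gamma_v$ onto $[0,K^{-5}]$. On the range of $I-P$ we have $\Gamma\le\Gamma_v/2$, so $\Tr(I-P)\Gamma_v\prec K^{-1/2}$ by \eqref{eq:trdist}. Now \eqref{eq:pre} with $B'=P$ shows $\|(I-P)\vr\|^2\prec K^{-1/12}$. Using \eqref{eq:pre} again with $B'=PBP$, we conclude
\[
\langle\vr,B\vr\rangle=\langle\vr,PBP\vr\rangle+O_\prec(K^{-1/24})=\Tr\Gamma B+O_\prec(K^{-1/24}).
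\]
This completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:toeplitz}}
Now $A=T_N(p)$, $\delta=N^{-\gamma}$ and $t=N\delta^2\le1$. Let $d(z)$ be the distance from $z$ to $p(S^1)$, and set
\[
\cJ(z,u):=\frac1{2\pi}\int_0^{2\pi}\frac{\dd\vartheta}{|p(e^{\ii\vartheta})-z|^2+u},\qquad \cJ(z):=\cJ(z,0).
\]
Then $\fm(z)=\min\{1,t\cJ(z)\}$ and
\begin{equation}\label{eq:Jcomp}
\cJ(z,u)\le\cJ(z)\le\big(1+u/d(z)^2\big)\cJ(z,u).
\end{equation}
Let $\bm 1_S$ denote the coordinate projection onto a set $S$. The following deterministic lemma is proved in Appendix~\ref{app:toeplitz}.

\begin{lemma}[Thermal state of a Toeplitz matrix]\label{lem:toeplitz}
The following hold uniformly in $|z|\le N^2$.
\begin{itemize}
\item[(a)] For all $u>0$ we have $|\Tr\Gamma^z(u)-t\cJ(z,u)|\le4m\delta^2/u$.
\item[(b)] If $u\ge0$ and $t\cJ(z,u)\lesssim1$, then $d(z)^2+u\gtrsim t^2$.
\item[(c)] We have $\|\Gamma^z\bm1_\cI\|\lesssim N^{2\gamma-2}$. For $j\in\cI$ we have $N(\Gamma^z)_{jj}=\fm(z)+O(N^{\gamma-1})$ and $N(\Gamma^z_1)_{jj}\lesssim1$.
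\end{itemize}
\end{lemma}

With very high probability $\|Y\|\le N^2$. In view of (c), part (i) follows from \eqref{eq:eth} with $B=\bm1_S$, and part (ii) follows from \eqref{eq:iso} with $\kappa=1$.

For part (iii) set $\theta:=N^{-(1-\gamma)/3}$ and $\varkappa:=\theta^{1/4}$, so that $\delta/t=\theta^3$ and $1/t=N\theta^6$. We must show that
\[
\mathcal O:=\{z:\ |z|\le N^2,\ t\cJ(z)\le1-\varkappa\}
\]
contains $O_\prec(N\theta)$ eigenvalues.

\smallskip\noindent\emph{Singular values.}
Fix $z\in\mathcal O$ and let $\rho=\rho(z):=\theta d(z)$. By (b) we have $d(z)\gtrsim t$, so $\delta/\rho\lesssim\theta^2$. We apply \eqref{eq:dyson} to $Y-z$ at $\eta\in\{2\rho,4\rho\}$, where $\hat K\ge\rho^2/\delta^2\gtrsim\theta^{-4}$. Together with (a) this gives
\[
1-\eta/\hat v=t\cJ(z,\hat v^2)\big(1+O_\prec(\theta^2)\big)+O_\prec(\delta^2/\rho^2).
\]
In particular $\eta/\hat v\ge\varkappa/2$ with very high probability. Hence $\hat v/d(z)\lesssim\theta/\varkappa$, and \eqref{eq:Jcomp} yields
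\[
\eta/\hat v=1-t\cJ(z)+O_\prec\big(t\cJ(z)\theta^2\varkappa^{-2}+\delta^2/\rho^2\big).
\]
Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $Y-z$, and let $k_0$ be the number of them in $[0,2\rho]$. By \eqref{eq:vhat},
\[
\frac{\delta^2k_0}{\rho^2}\lesssim\sum_i\Big(\frac{\delta^2}{\sigma_i^2+4\rho^2}-\frac{\delta^2}{\sigma_i^2+16\rho^2}\Big)
=\frac{\hat v(2\rho)}{2\rho}-\frac{\hat v(4\rho)}{4\rho}
\prec\frac{t\cJ(z)\theta^2}{\varkappa^4}+\frac{\delta^2}{\varkappa^2\rho^2}.
\]
Thus $k_0\prec N\theta\rho^2\cJ(z)+\varkappa^{-2}$.

\smallskip\noindent\emph{Eigenvalues.}
We use the following theorem of Tao and Vu \cite[Theorem~2.1]{TV}: for all $C,D>0$ there is a $C'$ such that, for every deterministic $Z$ with $\|Z\|\le N^C$, the smallest singular value of $Z+X$ exceeds $N^{-C'}$ with probability $1-O(N^{-D})$.

Suppose that $Y$ has $k>k_0$ eigenvalues within distance $\rho$ of $z$. By Weyl's inequality, the product of the $k$ smallest singular values of a matrix is at most the product of the $k$ smallest moduli of its eigenvalues. So $\sigma_1^{k_0}(2\rho)^{k-k_0}\le\rho^k$, that is, $2^k\le(2\rho/\sigma_1)^{k_0}$. The bound of Tao and Vu with $Z=(A-z)/\delta$ gives $k\prec k_0$. Hence in all cases
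\begin{equation}\label{eq:count}
\#\{\text{eigenvalues within distance $\rho(z)$ of $z$}\}\prec N\theta\rho(z)^2\cJ(z)+\varkappa^{-2}.
\end{equation}

\smallskip\noindent\emph{Covering.}
Choose a maximal set of points $z_l\in\mathcal O$ such that the discs around $z_l$ of radii $\rho(z_l)/3$ are disjoint. There are polynomially many of them. As $d$ is $1$-Lipschitz, the discs of radii $\rho(z_l)$ cover $\mathcal O$. On each disc, $d$ and $\cJ$ are comparable to their values at the centre. Summing \eqref{eq:count} over $l$ therefore bounds the number of eigenvalues in $\mathcal O$, in the sense of $\prec$, by
\[
\int_{\{d(w)\ge ct,\ |w|\le2N^2\}}\Big(N\theta\,\cJ(w)+\frac1{\varkappa^2\theta^2d(w)^2}\Big)\dd^2w
\lesssim N\theta\log N+\frac{t^{-1}+\log N}{\theta^{5/2}}\prec N\theta .
\]
For the first term we used Fubini's theorem. For the second we used that the $h$-neighbourhood of $p(S^1)$ has area $O(h+h^2)$. This proves (iii).\qed

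\section{Local laws with regular observables}\label{sec:ll}

\subsection{Basic quantities and master inequalities}
Fix deterministic $\eta$ and $v$. Dividing $A,\delta,\eta,v$ by $v$ does not change $\Pi$, $\hat K$, $\hat v/v$ or $\Gamma(v^2)$. We therefore normalise $v=1$ and write
\[
s:=\delta^2,\quad K:=\eta/s,\quad\psi:=K^{-1/2},\quad M:=M(1),\quad R:=MM^*=\Im M,\quad\Gamma:=\Gamma(1)=sE_2R .
\]
Then $\|M\|\le1$ and $\Tr R=2s^{-1}\Tr\Gamma$. Consider the events
\[
\Omega:=\{1/2\le\hat v\le2\},\qquad\Omega_k:=\{|\hat v-1|\le k/K\}.
\]
We assume $\eta\le2$, since otherwise $\Omega$ is empty. Then $s\le2/K$, and on $\Omega$ we have
\begin{equation}\label{eq:trivial}
\Tr\Pi\le2K,\qquad \Tr\Im G\le4/s,\qquad \|G\|_\hs\le2\sqrt K/\eta .
\end{equation}

Let $\cS[Z]:=s\Tr(ZE_2)E_1+s\Tr(ZE_1)E_2$, so that $\cS[G]=\ii(\hat v-\eta)$. As in \cite{CES,CEHS} we renormalise $WG$ by setting $\underline{WG}:=WG+\cS[G]G$. Since $\underline{WG}=1-(H_0-\ii\hat v)G$, we have
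\begin{equation}\label{eq:under}
M\underline{WG}=M-G+\ii(\hat v-1)MG .
\end{equation}
For $N\times N$ matrices $F$ and $B$ we define
\begin{equation}\label{eq:Ddef}
D(F,B):=\eta^2\Tr\big[M\big(\underline{WG}\,FG+\cS[GFG]\,G\big)B\big],\qquad
\Lambda(F):=\|\Pi^{1/2}F\Pi^{1/2}\|_\hs=\eta^2\|GFG\|_\hs .
\end{equation}
By \eqref{eq:under},
\begin{equation}\label{eq:Dexp}
\eta^{-2}D(F,B)=\Tr MFGB-\Tr GFGB+\ii(\hat v-1)\Tr MGFGB+\Tr M\cS[GFG]GB .
\end{equation}

\begin{proposition}[Master inequalities]\label{prop:master}
Let $K\gtrsim N^\epsilon$ and $1\le\Phi\le K^{1/20}$. Assume that, uniformly in deterministic vectors,
\begin{equation}\label{eq:apriori}
|(G-M)_{\vx\vy}|\prec\Phi\,\|M\vx\|\,\|M\vy\|\qquad\text{on }\Omega .
\end{equation}
\begin{itemize}
\item[(a)] On $\{|\hat v-1|\le1/8\}$ we have $|(M\underline{WG})_{\vx\vy}|\prec\Phi^8\psi\,\|M\vx\|\,\|M\vy\|$.
\item[(b)] Suppose that $\Phi=1$ and $\Tr\Gamma\le2$. Let $F,B$ be deterministic and Hermitian with $\|F\|\le3$, $\|B\|\le1$ and $\|\Gamma B\|\le K^{-3}$. Let $k\in\{1,2\}$ and $1\le\lambda\le\sqrt K$. If $\Lambda(F)\prec\lambda$ on $\Omega_{2k}$, then
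\[
|D(F,B)|\prec(\lambda^2/K)^{1/4}+K^{-1/6}\qquad\text{on }\Omega_k .
\]
\end{itemize}
\end{proposition}

We will use one simple consequence of isotropic bounds. If $|(G-M)_{\vx\vy}|\prec\phi\|M\vx\|\|M\vy\|$ on some event, then on that event, for deterministic $Z$,
\begin{equation}\label{eq:av}
|\Tr(G-M)Z|\prec\phi\,\|R^{1/2}ZR^{1/2}\|_\tr .
\end{equation}
This follows from the singular value decomposition of $R^{1/2}ZR^{1/2}$, because $MR^{-1/2}$ is unitary.

\subsection{Proof of Proposition \ref{prop:iso}}
We use a bootstrap with multiplicative steps, as in \cite{KY}. Let $\mathbf P(\eta)$ be the statement that, for every fixed $c>0$, the bound \eqref{eq:isolaw} without the factor $\hat K^{-1/2}$ holds on $\{\hat K\ge cN^\epsilon\}$. If $\varrho^{-1}\le v'/v\le\varrho$, the spectral theorem and the resolvent identity give
\begin{equation}\label{eq:Mcomp}
v'\|M(v')\vx\|^2\le\varrho\,v\|M(v)\vx\|^2,\qquad
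|(M(v')-M(v))_{\vx\vy}|\le\varrho\,v\|M(v)\vx\|\,\|M(v)\vy\|.
\end{equation}

If $\eta\ge\delta N^2$, then $\eta\le\hat v\le2\eta$, and $\|W\|\le\eta$ with very high probability. So $\mathbf P(\eta)$ follows from $G-M(\eta)=-M(\eta)(W-WGW)M(\eta)$ and \eqref{eq:Mcomp}.

Let $\tau:=\epsilon/50$ and $\eta':=N^\tau\eta$, and assume $\mathbf P(\eta')$. Primes refer to the scale $\eta'$. By the monotonicity noted after \eqref{eq:vhat}, we have $\hat K'\ge\hat K$ and $N^{-\tau}\le\hat v'/\hat v\le N^\tau$. Moreover,
\[
|(G-G')_{\vx\vy}|\le\eta'\|G^*\vx\|\,\|G'\vy\|\le N^\tau\big((\Im G')_{\vx\vx}(\Im G')_{\vy\vy}\big)^{1/2}.
\]
Fix a deterministic $v$ with $\eta v/\delta^2\gtrsim N^\epsilon$ and write $G-M(v)$ as the sum of $G-G'$, $G'-M(\hat v')$ and $M(\hat v')-M(v)$. Then $\mathbf P(\eta')$ and \eqref{eq:Mcomp} give \eqref{eq:apriori}, after normalisation, with $\Phi=N^{2\tau}\le K^{1/20}$.

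We apply Proposition~\ref{prop:master}(a) to all such $v$ in a geometric grid of ratio $1+N^{-C'}$ in $[\eta,\eta+\delta^2N/\eta]$, and we select the grid point closest to $\hat v$. For large $C'$ the last term of \eqref{eq:under} and the difference $M(v)-M(\hat v)$ are negligible, since all norms involved are polynomially comparable. We obtain \eqref{eq:isolaw} with $\Phi^8\hat K^{-1/2}\lesssim1$ in place of $\hat K^{-1/2}$. In particular $\mathbf P(\eta)$ holds.

After boundedly many steps $\mathbf P(\eta)$ holds for all $\eta\ge N^{-C}$. By \eqref{eq:Mcomp} it implies \eqref{eq:apriori} with $\Phi=1$. Repeating the previous paragraph with $\Phi=1$ proves \eqref{eq:isolaw}.\qed

\subsection{Proof of Proposition \ref{prop:two}}
We normalise $v=1$. We have just seen that \eqref{eq:apriori} holds with $\Phi=1$. On $\Omega_4$, replacing $M(\hat v)$ by $M$ in \eqref{eq:isolaw} costs $O(K^{-1})\|M\vx\|\|M\vy\|$, so there \eqref{eq:av} holds with $\phi=\psi$. We work on $\Omega_4$.

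\smallskip\noindent\emph{Step 1: The two-resolvent equation.}
Define the random linear functionals
\[
\alpha(B):=s\Tr M(E_1-E_2)GB,\qquad\beta(B):=-s\Tr ME_2GB=\eta^{-1}\Tr\Pi B\Gamma .
\]
The block form \eqref{eq:block} and $E_2ME_2=\ii\Gamma/s$ give
\begin{gather*}
\eta^2\Tr GFGB=-\Tr\Pi F\Pi B,\qquad\eta^2\Tr MFGB=-K\Tr F\Pi B\Gamma,\\
\eta^2\cS[GFG]=-s\Tr(\Pi^2F)\,E_1+s\Tr\big((\Pi-\Pi^2)F\big)\,E_2 .
\end{gather*}
We insert these into \eqref{eq:Dexp} and bound its first and third terms by \eqref{eq:trivial}. For $\|F\|,\|B\|\lesssim1$ this yields
\begin{equation}\label{eq:twoeq}
\Tr\Pi F\Pi\big(B-\alpha(B)I\big)=\beta(B)\Tr(\Pi-2\Pi^2)F+D(F,B)+O\big(K^2\|B\Gamma\|+K|\hat v-1|\big).
\end{equation}
This holds for each realisation, so $F$ may be random here. Note that $|\Tr(\Pi-2\Pi^2)F|\lesssim K$.

As $E_1-E_2$ anticommutes with $H_0$, we have $M(E_1-E_2)M=(E_2-E_1)R$. By \eqref{eq:av} and $\Tr R\le4/s$, for deterministic $B$ with $\|B\|\le1$,
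\begin{equation}\label{eq:alphabeta}
\alpha(B)=\Tr\Gamma B+O_\prec(\psi),\qquad s\beta(B)=\Tr\Gamma^2B+O_\prec(\psi\Tr\Gamma^2).
\end{equation}
In the second estimate we used $\|\Gamma^{1/2}B\Gamma^{3/2}\|_\tr\le\Tr\Gamma^2$, which is H\"older's inequality with exponents $4$ and $4/3$.

\smallskip\noindent\emph{Step 2: The singular component.}
We remove the term with $\beta(B)$ from \eqref{eq:twoeq}, distinguishing two cases.

If $s\ge K^{-3}$, then $|\beta(B)|\le2\|B\Gamma\|/s\le2K^{-2}$, so this term is $O(1/K)$. We set $\hat c:=0$, and below we omit all terms containing $\hat c$.

If $s<K^{-3}$, we set $\hat c:=\beta(B)/\beta(I)$. By \eqref{eq:alphabeta}, $|\hat c|\le2$ with very high probability, however small $\beta(I)$ may be. We subtract from \eqref{eq:twoeq} the same equation for the observable $I$, multiplied by $\hat c$. This cancels the term exactly. In this case $\|\Gamma\|\le s<K^{-3}$, so $I$ is admissible in Proposition~\ref{prop:master}(b). Also $\eta<K^{-2}$, so \eqref{eq:dyson} and \eqref{eq:alphabeta} give $1-\alpha(I)=O_\prec(\psi)$.

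In both cases we define
\begin{equation}\label{eq:yhat}
\hat y:=\alpha(B)+\hat c\,\big(1-\alpha(I)\big)=\Tr\Gamma B+O_\prec(\psi),
\end{equation}
which proves the first claim. The choice $F=(B-\hat yI)^*$ now gives
\begin{equation}\label{eq:key}
\Lambda(B-\hat yI)^2=D(F,B)-\hat c\,D(F,I)+O_\prec\big(K^{-1}+K|\hat v-1|\big).
\end{equation}

\smallskip\noindent\emph{Step 3: Two applications of the master inequality.}
Let $\mathring B:=B-(\Tr\Gamma B)I$. This matrix is deterministic and $\|\mathring B\|\le3$. By \eqref{eq:yhat} and linearity,
\begin{equation}\label{eq:linear}
D(F,\cdot)=D(\mathring B,\cdot)+O_\prec(\psi)\,D(I,\cdot),
\end{equation}
where the dot stands for $B$ or, in the second case, for $I$.

By \eqref{eq:trivial}, $\Lambda(\mathring B)$ and $\Lambda(I)$ are $O(\sqrt K)$. Proposition~\ref{prop:master}(b) with $\lambda=\sqrt K$ and $k=2$ shows that $D(\mathring B,\cdot)$ and $D(I,\cdot)$ are $O_\prec(1)$ on $\Omega_2$. So \eqref{eq:key} gives $\Lambda(B-\hat yI)\prec1$ there, and hence
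\[
\Lambda(\mathring B)\le\Lambda(B-\hat yI)+O_\prec(\psi)\Lambda(I)\prec1\qquad\text{on }\Omega_2 .
\]
We apply Proposition~\ref{prop:master}(b) again, now with $\lambda=1$ and $k=1$. It gives $D(\mathring B,\cdot)\prec K^{-1/6}$ on $\Omega_1$. On $\{|\hat v-1|\le K^{-2}\}$, \eqref{eq:key} and \eqref{eq:linear} then yield $\Lambda(B-\hat yI)^2\prec K^{-1/6}$.\qed

\section{Proof of the master inequalities, Proposition \ref{prop:master}}\label{sec:master}

\subsection{Cumulant expansion with a cutoff}
We estimate high moments recursively, as in \cite{HKR,EKS}. Since $\hat v$ is not known to concentrate, we insert a cutoff.

Sums over $a,b$ run over the positions in the two off-diagonal blocks of $W=(w_{ab})$. Let $\partial_{ab}$ be the Wirtinger derivative in $w_{ab}$, where $w_{ba}=\overline{w_{ab}}$. Then $\partial_{ab}G_{\vx\vy}=-G_{\vx a}G_{b\vy}$, and the same rule holds for $G^*$. We write $\partial^l$ for any product of $l$ derivatives from $\{\partial_{ab},\partial_{ba}\}$. Both quantities in Proposition~\ref{prop:master} have the form
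\begin{equation}\label{eq:div}
D=\sum_{ab}\big(w_{ab}U_{ba}-s\,\partial_{ba}U_{ba}\big).
\end{equation}
Fix a smooth $\chi_0:\mathbf R\to[0,1]$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. In the two parts we take
\begin{align*}
\text{(a)}&\quad U_{ba}=G_{b\vy}M_{\vx a}\ \text{ with }\|M\vx\|=\|M\vy\|=1,&\chi&=\chi_0(8(\hat v-1)),\\
\text{(b)}&\quad U=\eta^2GFGBM,&\chi&=\chi_0(K(\hat v-1)/k).
\end{align*}
Derivatives of $D$ are always computed from \eqref{eq:under} or \eqref{eq:Dexp}. These formulas show that $D$ and its derivatives are deterministically bounded by powers of $N$.

By a \emph{term of order} $\ell\ge1$ we mean a sum
\begin{equation}\label{eq:Theta}
\Theta=\sum_{ab}\kappa_{ab}\,(\partial^{l_0}U_{ba})\prod_{i=1}^{n}(\partial^{l_i}D^\#)\prod_{i=n+1}^{n_1}(\partial^{l_i}\chi),\qquad l_0+\dots+l_{n_1}=\ell .
\end{equation}
Here $l_i\ge1$ for $i\ge1$, so $n\le\ell$, and each $D^\#$ is $D$ or $\overline D$. The deterministic coefficients satisfy $|\kappa_{ab}|\lesssim s^{(\ell+1)/2}$ and are constant on each block. The sum $\sum_{ab}\kappa_{ab}\partial_{ba}U_{ba}$ is \emph{not} counted as a term.

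\begin{lemma}\label{lem:moment}
Let $\cE\ge N^{-C}$ be deterministic. If every term satisfies $|\Theta|\prec\cE^{n+1}$ on $\{\chi>0\}$, then $|D|\prec\cE$ on $\{\chi=1\}$.
\end{lemma}

\begin{proof}
We recall the cumulant expansion \cite{HK,HKR}. For a centred complex random variable $w$ with finite moments, a smooth function $f$ and $\varrho>0$,
\[
\E wf(w)=\sum_{1\le l+l'\le L}\frac{\kappa_{l+1,l'}}{l!\,l'!}\E\partial_w^{l}\partial_{\bar w}^{l'}f(w)+\mathcal R,
\]
where $\kappa_{l+1,l'}$ is the joint cumulant of $l+1$ copies of $w$ and $l'$ copies of $\bar w$, and
\[
|\mathcal R|\le C_L\Big(\E|w|^{L+2}\sup_{|w'|\le\varrho}|\nabla^{L+1}f(w')|+\E\big[|w|^{L+2}\bm1_{|w|>\varrho}\big]\,\|\nabla^{L+1}f\|_\infty\Big).
\]
Fix an integer $\nu\ge1$. In $\E(\chi^L|D|)^{2\nu}$ we replace one factor $D$ by \eqref{eq:div} and expand in each $w_{ab}$, with $f=U_{ba}\chi^{2\nu L}D^{\nu-1}\overline D{}^{\nu}$. Since $\E|w_{ab}|^2=s$, the contribution of $\partial_{ba}U_{ba}$ cancels. In all other contributions at most $L$ factors $\chi$ are differentiated. So they are bounded by constants times $\E|\Theta|\bm1_{\chi>0}(\chi^L|D|)^{2\nu-1-n}$.

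For the remainder we take $\varrho=\sqrt s\,K^{1/20}$. Its second part is then smaller than any power of $N$. For its first part, replace $w_{ab}$ by some $w'$ with $|w'|\le\varrho$. This is a rank one change of $Y$. By interlacing it changes $\Tr\Pi$ by at most $1$, and $\hat v$ by at most $1/K$. So if the modified matrix lies in the support of $\chi$, the original one lies in $\Omega$. There \eqref{eq:apriori} gives $|G_{cd}|\prec\Phi$ for $c,d\in\{a,b\}$. As $|w_{ab}|\prec\sqrt s$ and $\varrho\Phi\lesssim K^{-2/5}$, the resolvent identity for this $2\times2$ block gives the same bound for the modified matrix, uniformly in $w'$.

In each monomial of $\nabla^{L+1}f$, the number of factors other than $G_{cd}$, $G^*_{cd}$, $\eta(G^2)_{cd}$ and bounded functions of $\hat v$ is bounded in terms of $\nu$. Also $|\eta(G^2)_{cd}|\le\max(|G_{cc}|,|G_{dd}|)$. Hence the total remainder is at most $C_LN^{C_\nu}(\sqrt s\,\Phi)^{L}$, with $C_\nu$ independent of $L$. For large $L$ this is smaller than $\cE^{2\nu}$. We conclude that, for every $\xi>0$,
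\[
\E(\chi^L|D|)^{2\nu}\lesssim\cE^{2\nu}+N^\xi\sum_{n=0}^{2\nu-1}\cE^{n+1}\E(\chi^L|D|)^{2\nu-1-n}.
\]
As $\nu$ and $\xi$ are arbitrary, the inequalities of Young and Markov finish the proof.
\end{proof}

On $\Omega$, the assumption \eqref{eq:apriori} implies, for deterministic $\vx$ and $\vw$,
\begin{equation}\label{eq:basic}
|G_{\vx\vw}|+|G_{\vw\vx}|\prec\Phi\|M\vx\|\,\|\vw\|,\qquad
\eta\|G\vx\|^2=\eta\|G^*\vx\|^2=(\Im G)_{\vx\vx}\prec\Phi\|M\vx\|^2 .
\end{equation}

\subsection{Proof of the first master inequality}
We check the hypothesis of Lemma~\ref{lem:moment} with $\cE=\Phi^8\psi\le1$. With the unit vector $\vx':=M^*\vx$ we have
\[
D=M_{\vx\vy}-G_{\vx\vy}+\ii(\hat v-1)G_{\vx'\vy},\qquad\partial_{ab}\hat v=\tfrac{\ii}{2}\psi^2\,\eta(G^2)_{ba}.
\]
We call an entry of $G$ or $G^*$ \emph{external} if one of its arguments is $\vx$, $\vx'$ or $\vy$ and the other is $a$ or $b$. We call an entry of $G$, $G^*$ or $\eta G^2$ \emph{internal} if both arguments lie in $\{a,b\}$.

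Expand a term into monomials. Each differentiated $D^\#$ produces two external entries or a factor $\psi^2$, or both. So a monomial consists of $M_{\vx a}$, of $2n'+1$ external entries, of internal entries, and of a factor $\psi^{2n''}$, where $n'+n''\ge n$ and $n'\le\ell$. It may also contain bounded functions of $\hat v$ and factors $G_{\vx'\vy}=O_\prec(\Phi)$. It has at most $4\ell$ resolvent factors, and each of them costs at most one factor $\Phi$ below. We suppress this total loss of $\Phi^{4\ell}$ until the end.

\smallskip\noindent\emph{Second order cumulants, $\ell=1$.}
Apart from $M_{\vx a}$, the index $a$ occurs once. Summing over $a$ within a block replaces it by a deterministic vector $\vw$ with $\|\vw\|\le1$. The index $b$ occurs in two different factors, because the monomial $M_{\vx a}G_{bb}G_{a\vy}$ has been excluded. Cauchy--Schwarz in $b$ and \eqref{eq:basic} give $|\Theta|\prec s/\eta=\psi^2$. Restoring $\Phi^4$, this is at most $\cE^2\le\cE^{n+1}$.

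\smallskip\noindent\emph{Higher order cumulants, $\ell\ge2$.}
Let $q_a$ be the sum of the moduli of all external entries with index $a$. Let $h_{ab}$ be the sum of the moduli of all off-diagonal internal entries. The diagonal internal entries are bounded by $g_a:=\Im G_{aa}$, since $G_{aa}$ is purely imaginary. By \eqref{eq:trivial} and \eqref{eq:basic},
\[
q_a+g_a+h_{ab}\prec1,\qquad\sum_aq_a^2\prec\frac1\eta,\qquad\sum_ag_a\le\frac4s,\qquad\sum_bh_{ab}^2\lesssim\frac{g_a}\eta,\qquad\sum_a|M_{\vx a}|^2=1 .
\]
Each of $a$ and $b$ occurs $\ell+1$ times in a monomial. So we must bound $s^{(\ell+1)/2}\psi^{2n''}\Sigma$, where
\[
\Sigma:=\sum_{ab}|M_{\vx a}|\,q_a^{i}\,q_b^{j}\,g_a^{i'}g_b^{j'}h_{ab}^{\mu},\qquad i+2i'+\mu=\ell,\quad j+2j'+\mu=\ell+1,\quad i+j=2n'+1 .
\]

We first sum over $b$. If $j+\mu\ge2$, Cauchy--Schwarz gives $\eta^{-1}$, with an extra factor $g_a$ if $\mu\ge2$. If $j+\mu\le1$, then $j'\ge1$, and we get $(\eta s)^{-1/2}$ for $j+\mu=1$ and $s^{-1}$ for $j+\mu=0$. In all cases the bound is at most $s^{-1}\psi^{\min(j,2)}$.

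Next we sum over $a$. If $i\ge1$ we get $\eta^{-1/2}=s^{-1/2}\psi$. If $i=0$, then $i'\ge1$ or $\mu\ge2$, so a factor $g_a$ is present and we get $s^{-1/2}$. Using $\sqrt s\lesssim\psi$, we obtain
\[
s^{(\ell+1)/2}\Sigma\prec\psi^{e},\qquad e:=\ell-2+\min(i,1)+\min(j,2)\ge\ell-1 .
\]

We claim that $e\ge n'+1$. If $i\ge1$ and $j\ge2$, then $e=\ell+1$. Otherwise $i+j\le\ell+1$, so $n'\le\ell/2$. Then $\ell-1\ge n'+1$ unless $\ell=2$ and $n'=1$. In that case $(i,j)$ is $(0,3)$ or $(2,1)$, and $e=2$. This proves the claim.

The total exponent $e+2n''$ of $\psi$ is therefore at least $\max(n+1,\ell/2)$. Restoring the powers of $\Phi$, we get $\Phi^{4\ell}\psi^{e+2n''}\le\cE^{e+2n''}\le\cE^{n+1}$, as required.\qed

\subsection{Proof of the second master inequality}
Now $\Phi=1$ and $\cE=(\lambda^2/K)^{1/4}+K^{-1/6}$. By a \emph{chain} we mean a matrix $\eta^{j-1}GZ_1G\cdots Z_{j-1}G$ with $1\le j\le3$ resolvents and bounded deterministic $Z_i$, or its adjoint.

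By \eqref{eq:Dexp} and \eqref{eq:vhat}, $D$ is a linear combination with bounded coefficients of expressions
\[
\mathcal T_1,\qquad\mathcal T_2,\qquad K^{-1}\mathcal T_1\mathcal T_2,\qquad\text{where}\quad\mathcal T_1=\eta\Tr GZ,\quad\mathcal T_2=\eta^2\Tr GZ'GZ'',
\]
with bounded deterministic $Z,Z',Z''$. In the products $Z$ is either the identity or $BME_i$. So \eqref{eq:trivial}, \eqref{eq:av} and $\Tr R\le4/s$ show that both factors of a product are $O_\prec(K)$. The cutoff $\chi$ is a smooth function of $\eta\Tr G$ with bounded derivatives.

A first derivative of $\mathcal T_1$ or $\mathcal T_2$ is a sum of entries of chains. Each further derivative splits one chain into two. Hence, for $l\ge1$, both $\partial^lD^\#$ and $\partial^l\chi$ are sums of products of $l$ chain entries in which each of $a$ and $b$ occurs $l$ times. The coefficients are $O_\prec(1)$ and do not depend on $a,b$.

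\smallskip\noindent\emph{Second order cumulants, $\ell=1$.}
By \eqref{eq:trivial} each chain has Hilbert--Schmidt norm $O(\sqrt K/\eta)$. Also $\|U\|_\hs\le\Lambda(F)$ and
\[
\partial_{ab}U_{ba}=-G_{ba}U_{ba}-\eta^2(GFG)_{ba}(GBM)_{ba}.
\]
So in all cases Cauchy--Schwarz in $(a,b)$ gives, on $\{\chi>0\}\subset\Omega_{2k}$,
\[
|\Theta|\prec s\,\Lambda(F)\frac{\sqrt K}{\eta}\prec\frac{\lambda}{\sqrt K}\le\min(\cE,\cE^2).
\]

\smallskip\noindent\emph{Higher order cumulants, $\ell\ge2$.}
Set $\omega_{ab}:=|M_{ab}|+|M_{ba}|+(R_{aa}R_{bb})^{1/2}$. Then $\omega_{ab}\le3$ and $\sum_{ab}\omega_{ab}^2\lesssim\Tr R+(\Tr R)^2\lesssim s^{-2}$. By \eqref{eq:apriori} and \eqref{eq:basic}, off-diagonal chain entries are $O_\prec(\omega_{ab})$, and a diagonal entry at $c\in\{a,b\}$ is $O_\prec(R_{cc})$.

Each monomial equals $\eta$ times $\ell$ chain entries times one factor $(GBM)_{ca}$ or $\eta(GFGBM)_{ca}$. By \eqref{eq:basic} this last factor is $O_\prec(R_{cc}^{1/2}\|BM\|)$. If $c=b$, then the chain entries contain equally many diagonal entries at $a$ and at $b$. If $c=a$, they contain one more at $b$, and $R_{aa}^{1/2}R_{bb}\le\omega_{ab}$. In both cases the monomial is $O_\prec(\eta\|BM\|\omega_{ab}^\ell)$.

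Finally, $s\|BM\|^2=\|B\Gamma B\|\le K^{-3}$ and $s\le2/K$. Therefore
\[
|\Theta|\prec s^{(\ell+1)/2}\,\eta\,\|BM\|\,s^{-2}=K\sqrt s\,\|BM\|\,s^{(\ell-2)/2}\lesssim K^{-(\ell-1)/2}\le K^{-(\ell+1)/6}\le\cE^{n+1}.
\]
Lemma~\ref{lem:moment} completes the proof.\qed

\appendix

\section{The thermal state of a Toeplitz matrix: Proof of Lemma \ref{lem:toeplitz}}\label{app:toeplitz}

Let $q(\vartheta):=|p(e^{\ii\vartheta})-z|^2+u$ and $Q:=(A-z)^*(A-z)+u$. Let $T$ be the $N\times N$ Toeplitz matrix with symbol $1/q$. Its diagonal entries equal $\cJ(z,u)$, and $0\le T\le1/\min q$.

\smallskip\noindent(a) For $2m<j\le N-2m$, the $j$th row of $Q$ coincides with the full row of the bi-infinite Toeplitz matrix with symbol $q$. Hence $I-QT$ vanishes outside the remaining $4m$ rows. So
\begin{equation}\label{eq:rank}
Q^{-1}-T=Q^{-1}(I-QT)
\end{equation}
has rank at most $4m$. It is a difference of two matrices between $0$ and $1/u$, so its norm is at most $1/u$. Taking the trace proves (a).

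\smallskip\noindent(b) Let $\varrho^2:=\min q=d(z)^2+u$. As $t\le1$ we may assume $\varrho\le1$. The function $\sqrt q$ is Lipschitz with a constant depending only on $p$. So $q\lesssim\varrho^2+|\vartheta-\vartheta_0|^2$, where $\vartheta_0$ is a minimiser. Thus $\cJ(z,u)\gtrsim1/\varrho$, which gives $\varrho\gtrsim t$.

\smallskip\noindent(c) Let $\kappa\in\{0,1\}$ and $u=u_\kappa(z)\ge\delta^2$. By (a) we have $t\cJ(z,u)\le2+4m$, so $\min q\gtrsim t^2$ by (b). The analytic continuation of the trigonometric polynomial $q$ satisfies
\[
|q(\vartheta+\ii y)-q(\vartheta)|\le C|y|\sqrt{q(\vartheta)}+Cy^2\le q(\vartheta)/2\qquad\text{for }|y|\le ct .
\]
Shifting the contour in the Fourier integral gives $|T_{jk}|\lesssim t^{-2}e^{-ct|j-k|}$. For $j\in\cI$ the $j$th column of $I-QT$ therefore has norm at most $N^Ce^{-c(\log N)^2}$. By \eqref{eq:rank}, $\|(\Gamma^z_\kappa-\delta^2T)\bm1_\cI\|\le N^{-10}$ for large $N$. Hence
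\[
\|\Gamma^z_\kappa\bm1_\cI\|\lesssim\delta^2/t^2=N^{2\gamma-2},\qquad N(\Gamma^z_\kappa)_{jj}=t\cJ(z,u)+O(N^{-9})\lesssim1\quad(j\in\cI).
\]

It remains to show $t\cJ(z,u)=\fm(z)+O(\delta/t)$ for $\kappa=0$; note that $\delta/t=N^{\gamma-1}$. Suppose that $u>\delta t$. Then $u>\delta^2$, so $\Tr\Gamma^z=1$, and (a) gives $t\cJ(z,u)=1+O(\delta/t)$. By \eqref{eq:Jcomp} also $\fm(z)=1+O(\delta/t)$.

Suppose that $u\le\delta t$. Then $d(z)^2=\min q-u\gtrsim t^2$, and \eqref{eq:Jcomp} gives $t\cJ(z,u)=t\cJ(z)+O(\delta/t)$. Summing $(\Gamma^z)_{jj}$ over $\cI$ and using $\Tr\Gamma^z\le1$, we also get $t\cJ(z,u)\le N/|\cI|+O(N^{-9})=1+O(\delta/t)$. The two estimates together prove the claim.\qed

\section{Gaussian noise: Proof of Proposition \ref{prop:gauss}}\label{app:gauss}

We use the partial Schur decomposition; see \cite{Fy18}, and \cite{Fy25} for its Kac--Rice form. It parametrises $Y$ by an eigenpair $(z,\vr)$, the compression $Y'$ of $Y$ to $\vr^\perp$, and one row, with Jacobian proportional to $|\det(Y'-z)|^2$. We integrate out $Y'$ and the row. The intensity of eigenpairs, with respect to Lebesgue measure in $z$ and the uniform measure in $\vr$, is then proportional to
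\[
e^{-\|(A-z)\vr\|^2/\delta^2}\,\mathcal P(\vr),\qquad\mathcal P(\vr):=\E|\langle\vr,\operatorname{adj}(Y-z)\vr\rangle|^2 .
\]
Here we used that the determinant of the compression of a matrix $Z$ to $\vr^\perp$ is $\langle\vr,\operatorname{adj}(Z)\vr\rangle$. The total intensity is $N$. Let $\pi_z$ be the normalised conditional law of $\vr$ given $z$, where $|z|\le N^2$.

\smallskip\noindent\emph{Comparison with a Gaussian vector.}
Choose the real number $\tilde u$ such that $\widetilde\Gamma:=\delta^2((A-z)^*(A-z)+\tilde u)^{-1}$ is positive definite with trace one. Then $\widetilde\Gamma\ge\Gamma^z\ge N^{-C}$. Let $\vg$ be a centred complex Gaussian vector with covariance $\widetilde\Gamma$, and let $\mu_z$ be the law of $\vg/\|\vg\|$. We claim that
\begin{equation}\label{eq:contig}
\pi_z\le N^C\mu_z .
\end{equation}
With $h(\vr):=\langle\vr,\widetilde\Gamma^{-1}\vr\rangle$, the density of $\mu_z$ is proportional to $h^{-N}$. So $\dd\pi_z/\dd\mu_z$ is proportional to $\mathcal P\cdot(h/N)^Ne^{N-h}$, which is at most $\max\mathcal P$, the maximum over the sphere. It suffices to show that this function exceeds $N^{-C}\max\mathcal P$ with $\mu_z$-probability at least $cN^{-2}$.

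Under $\mu_z$, the variable $1/h$ is a convex combination of the eigenvalues of $\widetilde\Gamma$ with weights uniform on the simplex. So it is log-concave, has mean $1/N$ and lies in $[0,1]$. A log-concave variable with variance $\sigma^2$ is within $a$ of its mean with probability at least $c\min(1,a/\sigma)$. Hence $|h-N|\le1$ with probability at least $cN^{-2}$, and then $(h/N)^Ne^{N-h}\ge1/2$.

Next, $\mathcal P$ is a non-negative homogeneous polynomial of degree four. For every matrix $Z$ we have $\E|\langle\vg,Z\vg\rangle|^2\ge\|\widetilde\Gamma^{1/2}Z\widetilde\Gamma^{1/2}\|_\hs^2\ge N^{-2C}\|Z\|^2$, so $\E\mathcal P(\vg)\ge N^{-2C}\max\mathcal P$. The Carbery--Wright inequality \cite{CW} states that such a polynomial satisfies $\mathcal P(\vg)\le a\E\mathcal P(\vg)$ with probability $O(a^{1/4})$. We take $a=N^{-9}$. Also $\|\vg\|^2\le N^3$ outside an event of probability $N^{-3}$. Both exceptional probabilities are $o(N^{-2})$, which proves \eqref{eq:contig}.

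\smallskip\noindent\emph{Conclusion.}
By \eqref{eq:contig} it is enough to prove the asserted bound for $\vg/\|\vg\|$ with very high probability, uniformly in bulk points $z$. Write $\vg$ as a sum of independent Gaussian vectors with covariances $\Gamma^z$ and $\widetilde\Gamma-\Gamma^z$. Let $\vg'$ be the restriction of the first summand to $\cI$. By Lemma~\ref{lem:toeplitz}(c),
\[
\|\vg-\vg'\|^2\prec\E\|\vg-\vg'\|^2=1-\Tr\Gamma^z\bm1_\cI\lesssim N^{-(1-\gamma)/12}.
\]
The same lemma gives $\E\|\vg'\|^2=1-o(1)$ and $\E\|\vg'\|_4\lesssim N^{-1/4}$. It also shows that, as functions of a standard Gaussian vector, $\|\vg'\|$ and $\|\vg'\|_4$ have Lipschitz constants $O(N^{\gamma-1})$ and $O(N^{-1/4+(\gamma-1)/2})$. For the latter we use $\|\cdot\|_4^2\le\|\cdot\|_2\|\cdot\|_\infty$. By Gaussian concentration, $\|\vg\|\ge1/2$ and $\|\vg'\|_4\lesssim N^{-1/4}$ with very high probability. The claim follows from $\sum_{j\in S}|g'_j|^2\le|S|^{1/2}\|\vg'\|_4^2$.\qed

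\end{document}
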